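\documentclass[11pt,leqno]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\cplxs}{\mathbb{C}}
\newcommand{\eee}{\mathcal{E}}
\newcommand{\cue}{\mathcal{Q}}
\newcommand{\zee}{\mathcal{Z}}
\newcommand{\expect}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\artanh}{artanh}

\title{On the global convergence of pole swapping\\ with steady streams of shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pole-swapping algorithm in which one fixed shift streams down a Hessenberg pencil
while another streams up is analyzed. It is shown that, after a tiny random
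perturbation, two constant shifts are enough to split any pencil into pieces of
comparable size. The shifts are cheap to find and need not approximate eigenvalues.
The result is a globally convergent floating-point algorithm of QZ type. It computes a
generalized Schur form of every $n\times n$ pencil, with backward error $\delta$, in an
expected $O(n\log(n/\delta))$ parallel steps with $O(\log(n/\delta))$ bits of precision.
Up to the logarithm, no pole-swapping algorithm can use fewer steps. A blocked variant
runs in nearly matrix multiplication time. The convergence proof rests on a discrete
virial identity.
\end{abstract}

\noindent\textbf{Key words.} eigenvalue, QZ algorithm, pole swapping, global convergence,
parallel algorithm

\smallskip
\noindent\textbf{AMS subject classifications.} 65F15, 15A22, 65Y05, 65Y20

\section{Introduction}

Dense eigenvalue problems are normally solved by Francis's algorithm \cite{Fra61} or, for
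a pencil $A-\lambda B$, by the QZ algorithm \cite{MolSte73}. Both find the eigenvalues a
few at a time at the bottom of the matrix, using shifts that are continually improved.
Global convergence theorems for nonsymmetric matrices are recent \cite{BGS1,BGS2}, and we
know of none in the literature for QZ iterations on general pencils.

The QZ algorithm belongs to the larger family of pole-swapping algorithms
\cite{CaMeVa19,CaMaVaWa20}, in which shifts can travel in both directions. Camps, Mach,
Vandebril, and Watkins \cite[\S\,6]{CaMaVaWa20} made two speculative proposals for using
this freedom. One is to split the pencil in the middle. The other is to feed in steady
streams of shifts at both ends, so that about $n/2$ swaps take place at once. They noted
the same obstacle in both cases: it is not clear where the shifts should come from. A
shift takes about $n$ steps, or $O(n^3)$ flops, to cross the pencil, so the usual
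improvement of shifts from one iteration to the next is not available.

In this paper we show that the shifts do not have to be improved. We feed in the same
shift $\rho$ at the top and the same shift $\tau$ at the bottom, over and over. Provided
that the numbers $\log|(\lambda_i-\rho)/(\lambda_i-\tau)|$ are reasonably spread out, the
pencil splits in the middle after $O(n\log(n/\delta))$ steps, where $\delta$ is the
backward error that we are willing to accept. Suitable shifts can be found by evaluating
$O(\log(n/\delta))$ Hessenberg determinants.

The pieces shrink geometrically and can be treated simultaneously, so the whole
generalized Schur form is also obtained in $O(n\log(n/\delta))$ steps. This holds for every
pencil, in floating-point arithmetic with $O(\log(n/\delta))$ bits. We show that
$\Omega(n)$ steps are necessary. Moreover, since the shifts are known far in advance, the
work can be regrouped into $O(n^{\omega}\log(n/\delta))$ flops, where $\omega$ is any number
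larger than the exponent of matrix multiplication. For comparison, the best bound that we
have found in the literature at this precision is $O(n^3\log^2(n/\delta))$, for a single
matrix \cite{Col26}.

Our algorithm is randomized and uses complex single shifts. The constants are large, we
have made no effort to reduce them, and we do not claim that the algorithm as stated is
competitive in practice.

\section{Hessenberg pairs and steady streams}\label{sec:pairs}

The norm is the $2$-norm, $\eee_k=\operatorname{span}\{e_1,\dots,e_k\}$, and all congruences
are modulo $2$. Constants hidden by $O(\cdot)$ are absolute, except that they may depend on
the matrix multiplication algorithm when one is used. We adopt the standard model of
floating-point arithmetic \cite{Hig02} with unit roundoff $u$ and no overflow or underflow.
Square roots, logarithms, exponentials, and Gaussian random numbers are assumed to be
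available to working precision at unit cost.

A \emph{core} $Q_j$ is a unitary matrix that acts only on indices $j$ and $j+1$. A
\emph{step} is a round of $O(1)$ operations on each of $n^2$ processors. In one step we can
apply any number of cores to disjoint pairs of rows and to disjoint pairs of columns.

Let $A$ and $B$ both be upper Hessenberg. We call $(a_{k+1,k},b_{k+1,k})$ the
\emph{subdiagonal pair} at position $k$. We represent a pole $\alpha/\beta$ by a unit
vector $\sigma=(\alpha,\beta)$ and write $M(\sigma)=\beta A-\alpha B$. The pair $(A,B)$ has
\emph{pole} $\sigma_k$ at position $k$ if its $k$th subdiagonal pair is a multiple of
$\sigma_k$, that is, if $M(\sigma_k)_{k+1,k}=0$. We store the poles
$\sigma_1,\dots,\sigma_{n-1}$ in a separate list. They then make sense even where a
subdiagonal pair is zero, and we need not assume that $(A,B)$ is proper.

\subsection*{Moves with known poles}

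Let $\sigma_0$ and $\sigma_n$ be shifts waiting to enter at the top and bottom. For
$1\le j\le n$, \emph{move $j$} interchanges $\sigma_{j-1}$ and $\sigma_j$ by the equivalence
\[
(A,B)\ \to\ Q_j^*(A,B)Z_{j-1},\qquad Z_0=Q_n=I.
\]
Here $Q_j^*$ annihilates the $(j+1,j)$ entry of $M(\sigma_{j-1})$, and $Z_{j-1}$ annihilates
the $(j,j-1)$ entry of $M(\sigma_j)$. If the entry is already zero, the core is $I$. Moves
$1$ and $n$ are the type~I moves of \cite{CaMeVa19,CaMaVaWa20}, and the others are of
type~II.

In floating-point arithmetic we add two rules. First, if the computed value of the
distance $\chi=|\alpha_{j-1}\beta_j-\alpha_j\beta_{j-1}|$ is less than $\sqrt u$, both cores
are taken to be $I$. Second, after the move we set the $(j+1,j-1)$ entries to zero and
project the subdiagonal pairs at positions $j-1$ and $j$ orthogonally onto their new poles.
Thus every subdiagonal pair is always within $O(u)$ of a multiple of its pole. The
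following crude bound is all that we need.

\begin{lemma}\label{lem:move}
If $\norm{A},\norm{B}\le2$, the result of a move is within $O(\sqrt u)$ of
$Q_j^*(A,B)Z_{j-1}$, for exact cores that are within $O(u)$ of the computed ones. A zero
subdiagonal pair remains zero.
\end{lemma}

\begin{proof}
Let $1<j<n$. In rows $j,j+1$ and columns $j-1,j$, the matrices $M(\sigma_{j-1})$ and
$M(\sigma_j)$ are transformed as follows, where $0$ stands for $O(u)$:
\[
\begin{bmatrix}0&\times\\0&\times\end{bmatrix}\to
\begin{bmatrix}\times&\times\\0&0\end{bmatrix},\qquad
\begin{bmatrix}\times&\times\\0&0\end{bmatrix}\to
\begin{bmatrix}0&\times\\0&\times\end{bmatrix}.
\]
So the projections make changes of size $O(u)$. The $(j+1,j-1)$ entries of both matrices
are $O(u)$, so those of $A$ and $B$ are $O(u/\chi)=O(\sqrt u)$. Moves $1$ and $n$ involve
only a projection of size $O(u)$. If the first rule applies, the projections make changes
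of size $O(\chi+u)=O(\sqrt u)$.

If the pair at position $j-1$ is zero, then $Z_{j-1}=I$, and $Q_j^*$ combines it only with
zeros. If the pair at position $j$ is zero, then $Q_j=I$, and the same is true of $Z_{j-1}$.
\end{proof}

\subsection*{Two constant streams}

Fix two shifts $\rho$ and $\tau$. The step from time $t$ to time $t+1$ consists of all moves
$j\equiv t+1$, with $\sigma_0=\rho$ and $\sigma_n=\tau$. These moves do not affect each
other's data. This is the scheme of \cite[\S\,6]{CaMaVaWa20}, with constant shifts. At time
$t$ the poles at positions $k\equiv t$ are traveling down and the others are traveling up.
After $2n$ steps all of the original poles have left, and the list alternates between
\[
\tau,\ \rho,\ \tau,\ \rho,\ \dots\qquad\mbox{and}\qquad\rho,\ \tau,\ \rho,\ \tau,\ \dots.
\]
From then on position $k$ holds $\rho$ if $k\equiv t$ and $\tau$ if $k\not\equiv t$.

\section{Building an algorithm from the streams}\label{sec:alg}

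Let $n\ge2$, $0<\delta\le1/2$, and $L=\log(n/\delta)$. If $A$ or $B$ is zero, a QR
decomposition solves the problem. Otherwise we scale $A$ and $B$ separately to have
Frobenius norms between $1/4$ and $1$, and we divide $\delta$ by $4\sqrt n$. It is then
enough to achieve an absolute error $\delta$. The algorithm uses two parameters $K$ and
$\kappa$ of size $(n/\delta)^{O(1)}$, which are fixed in Section~\ref{sec:use}, and a
deflation threshold $\eta=1/(8nK)$.

\subsection*{Perturbation and reduction}

Let $\gamma=\delta/(100n)$, let $N_1$ and $N_2$ have independent standard complex Gaussian
entries, and form
\begin{equation}\label{eq:pert}
(\tilde A,\tilde B)=(A+\gamma N_1,\ B+\gamma N_2).
\end{equation}
If the computed Frobenius norm of either perturbation exceeds $\delta/5$, start over.
Reduce $(\tilde A,\tilde B)$ to Hessenberg-triangular form by
Proposition~\ref{prop:reduce}. All poles are now infinite.

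\subsection*{The iterative phase}

Consider a diagonal block of order $\nu\ge2$, initially the whole pair. Its \emph{middle
positions} are those $k$ with $\lfloor\nu/40\rfloor<k<\nu-\lfloor\nu/40\rfloor$. An
\emph{attempt} on this block consists of the following.
\begin{enumerate}
\item Choose $\rho$ and $\tau$ by the procedure of Section~\ref{sec:shifts}.
\item Run the streams for $2\nu+T+1$ steps, where $T=\lceil17000\,\nu\log\kappa\rceil$.
Whenever a move leaves a subdiagonal pair of computed norm at most $\eta$ at a middle
position, set that pair to zero.
\end{enumerate}
The attempt succeeds if it ends with a zero pair at a middle position. In that case we
split the block there into two blocks, each of order less than $39\nu/40$, and we treat the
two in parallel in the same way. The cores are of course applied to entire rows and
columns of the big pair, and accumulated. A block at depth $d\ge0$ of the recursion is
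allowed $20(d+1)$ attempts. If they all fail, we start over from (\ref{eq:pert}) with new
random numbers.

\begin{theorem}\label{thm:main}
There is a constant $c$ such that the following holds for all
$A,B\in\cplxs^{n\times n}$, all $0<\delta\le1/2$, and all $u\le(\delta/n)^c$. The algorithm
terminates with probability one. It returns upper triangular $A_T$ and $B_T$, together with
matrices within $\delta$ of unitary matrices $Q$ and $Z$, such that
\[
\norm{A-QA_TZ^*}\le\delta\norm{A}\quad\mbox{and}\quad\norm{B-QB_TZ^*}\le\delta\norm{B}.
\]
The expected number of steps is $O(n\log(n/\delta))$, and the expected number of moves is
$O(n^2\log(n/\delta))$.
\end{theorem}

The pencil may be defective or even singular. If $B=I$, then $Z^*AZ$ is within
$O(\delta)\norm{A}$ of the triangular matrix $B_T^{-1}A_T$, so the standard eigenvalue problem
is included. The proof occupies the next three sections.

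\section{Convergence theory}\label{sec:conv}

Everything in this section is deterministic. Let $F$ and $G$ be nonzero multiples of
$M(\rho)$ and $M(\tau)$, and restart the clock after the first $2n$ steps. Let $Q^{(t)}$ and
$Z^{(t)}$ be the products of all the exact cores used up to time $t$, and put
\[
F_t=Q^{(t)*}FZ^{(t)},\quad G_t=Q^{(t)*}GZ^{(t)},\quad
\cue_k(t)=Q^{(t)}\eee_k,\quad \zee_k(t)=Z^{(t)}\eee_k .
\]
Write $[X]_k$ for the lower left $(n-k)\times k$ block of $X$. We call any sequence of
unitary matrices $Q^{(t)},Z^{(t)}$ an \emph{$\epsilon$-stream} for $(F,G)$ if, for $1\le k<n$,
\begin{align}
\cue_k(t+1)&=\cue_k(t)\quad\mbox{and}\quad\norm{[F_t]_k}\le\epsilon
&&\mbox{when }k\equiv t,\label{eq:s1}\\
\zee_k(t+1)&=\zee_k(t)\quad\mbox{and}\quad\norm{[G_t]_k}\le\epsilon
&&\mbox{when }k\not\equiv t.\label{eq:s2}
\end{align}
In exact arithmetic the streams satisfy this with $\epsilon=0$. In floating-point
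arithmetic they satisfy it with a small $\epsilon$, by backward stability alone. We will
never compare the computed iterates with the exact ones.

Suppose $G^{-1}F=V\Lambda V^{-1}$ with $\Lambda$ diagonal, and let $f_i=\log|\Lambda_{ii}|$. Up
to an additive constant, $f_i$ is $\log|(\lambda_i-\rho)/(\lambda_i-\tau)|$. We measure the
size and the spread of these numbers by
\[
S=1+\sum_{i=1}^n|f_i|\quad\mbox{and}\quad
D_m=\min_{c\in\mathbb R}\ \min_{|I|=m}\ \sum_{i\in I}\log\cosh(f_i-c).
\]
Thus $D_m$ is small only if some $m$ of the $f_i$ are nearly equal.

\begin{theorem}\label{thm:split}
There is a constant $c_0$ with the following property. Let $\kappa\ge n+1$ be an upper
bound for $\norm{F}$, $\norm{G}$, $\norm{F^{-1}}$, $\norm{G^{-1}}$, and
$\norm{V}\norm{V^{-1}}$. Let $a\ge0$, $m\ge2$, and $a+m\le n$. Consider an $\epsilon$-stream
at times $0,\dots,T+1$, where $T\ge1$ and $\epsilon\le\kappa^{-c_0}/T$. If
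\begin{equation}\label{eq:nodefl}
|(G_t)_{k+1,k}|\ge1/\kappa\qquad\mbox{whenever}\quad a<k<a+m,\quad0\le t\le T,\quad k\equiv t,
\end{equation}
then
\[
T\,D_m\le40\,nS\log\kappa .
\]
\end{theorem}

When $S$ and $D_m$ are both of order $n$, the theorem says that there must be a deflation
between positions $a$ and $a+m$ within $O(n\log\kappa)$ steps. It requires no gap between
consecutive $f_i$ and nothing about the initial subspaces.

The idea of the proof is mechanical. We associate with the iteration $n$ particles on a
line. Until a deflation occurs, neighbors cannot drift more than $O(\log\kappa)$ apart. To
keep particles of different velocities together takes a steady transfer of momentum, but
the total amount that can pass through any one position is at most $S$.

Call a quantity \emph{negligible} if its norm is at most $\kappa^{O(1)}\epsilon$, and write
$\doteq$ for equality up to a negligible quantity. We take $c_0$ so large that any $T$ of the
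negligible quantities that occur below add up to at most $1/10$. All matrices that we
invert, and all positive numbers whose logarithms we compare, are bounded by
$\kappa^{O(1)}$ together with their inverses. The same holds for the positive definite
matrices whose log-determinants we compare. These operations therefore preserve $\doteq$.

\subsection*{A change of inner product}

The norm of $[Q^*FZ]_k$ depends only on the spaces $Q\eee_k$ and $Z\eee_k$. Hence, by
(\ref{eq:s1}) and (\ref{eq:s2}), the norm of $[Q^{(t+1)*}FZ^{(t)}]_k$ equals that of $[F_t]_k$ if
$k\equiv t$ and that of $[F_{t+1}]_k$ otherwise. In both cases it is at most $\epsilon$.
Likewise $\norm{[Q^{(t)*}GZ^{(t+1)}]_k}\le\epsilon$ for every $k$. It follows that
\[
Z^{(t+2)*}G^{-1}FZ^{(t)}=\bigl(Q^{(t+1)*}GZ^{(t+2)}\bigr)^{-1}\bigl(Q^{(t+1)*}FZ^{(t)}\bigr)
\]
is upper triangular up to a negligible error. For $\epsilon=0$ this says that
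$\zee_k(t+2)=G^{-1}F\zee_k(t)$, as predicted by the theory in \cite[\S\S\,4,\,5]{CaMaVaWa20}.

Now take QR decompositions $V^{-1}Z^{(t)}=P_tY_t$, with $P_t$ unitary and $Y_t$ upper
triangular. Let $R_t$ be the triangular factor, with positive diagonal, in the QR
decomposition of $\Lambda P_t$. For $0\le t<T$ the matrix
\[
X_t=P_{t+2}^*\Lambda P_t=Y_{t+2}\bigl(Z^{(t+2)*}G^{-1}FZ^{(t)}\bigr)Y_t^{-1}
\]
is upper triangular up to a negligible error. So are the unitary matrix $X_tR_t^{-1}$ and
its inverse, which is its adjoint. Therefore
\begin{equation}\label{eq:xr}
X_t\doteq\Theta_tR_t\quad\mbox{for a diagonal unitary matrix }\Theta_t.
\end{equation}

Define the \emph{velocities} $\ell_k$ and their partial sums and differences by
\[
\ell_k(t)=\log(R_t)_{kk},\qquad U_k(t)=\ell_1(t)+\dots+\ell_k(t),\qquad
g_k(t)=\ell_k(t)-\ell_{k+1}(t).
\]
The singular values of $R_t$ are the $e^{f_i}$. By Weyl's majorization theorem
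\cite[Ch.~II]{Bha97}, the vector $(\ell_k(t))$ is the image of the vector $(f_i)$ under a
doubly stochastic matrix. In particular, $U_k(t)$ lies between the sum of the $k$ smallest
and the sum of the $k$ largest $f_i$. Since $|f_i|\le2\log\kappa$, we get
\begin{equation}\label{eq:weyl}
|\ell_k(t)|\le2\log\kappa,\qquad\sum_k|\ell_k(t)|\le S,\qquad|U_k(t)-U_k(t')|\le S-1 .
\end{equation}
The number $e^{U_k(t)}$ is the factor by which $\Lambda$ multiplies volumes in the space
$V^{-1}\zee_k(t)$. Hence $U_0=0$ and $U_n$ are constant, and
\begin{equation}\label{eq:rest}
U_k(t+1)=U_k(t)\quad\mbox{when }k\not\equiv t .
\end{equation}

\subsection*{Three lemmas}

Partition the first $k$ rows of $R_t$ as $[\,R_{11}\ R_{12}\,]$ with $R_{11}$ square, let
$N=R_{11}^{-1}R_{12}$, and put
\[
\Delta_k(t)=\tfrac12\log\det(I+NN^*)\ge0,\qquad d_k(t)=U_k(t+1)-U_k(t),
\]
with $\Delta_0=\Delta_n=0$. The first lemma bounds the momentum that passes through
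position $k$.

\begin{lemma}\label{lem:impulse}
For every $k$ we have $\sum_{t<T}\Delta_k(t)\le2S$ and $\sum_{t<T}|d_k(t)|\le S$.
\end{lemma}

\begin{proof}
Since $\Lambda$ is normal, (\ref{eq:xr}) gives
\[
R_{t+2}^*R_{t+2}=P_{t+2}^*\Lambda^*\Lambda P_{t+2}=X_tX_t^*\doteq\Theta_tR_tR_t^*\Theta_t^* .
\]
The leading $k\times k$ block of $R_tR_t^*$ is $R_{11}(I+NN^*)R_{11}^*$. Comparing the
determinants of the leading blocks, we find that
\[
U_k(t+2)\doteq U_k(t)+\Delta_k(t).
\]
Summing over $t$ and using (\ref{eq:weyl}), we get the first bound. By (\ref{eq:rest}),
$d_k(t)=0$ if $k\not\equiv t$ and $d_k(t)\doteq\Delta_k(t)$ if $k\equiv t$. The negative part
of $d_k(t)$ is therefore negligible, and $\sum_t|d_k(t)|\le U_k(T)-U_k(0)+1/5\le S$.
\end{proof}

Define the \emph{positions} by $x_k(t)=\sum_{r<t}\ell_k(r)$. The second lemma is the only
place where (\ref{eq:nodefl}) is used.

\begin{lemma}\label{lem:gap}
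If $a<k<a+m$ and $0\le t\le T$, then $|x_k(t)-x_{k+1}(t)|\le17\log\kappa$.
\end{lemma}

\begin{proof}
Let $\Omega_t=Z^{(t)*}Z^{(t+1)}$ and $W_t=P_t^*P_{t+1}=Y_t\Omega_tY_{t+1}^{-1}$. Both are unitary
and leave $\eee_j$ invariant for $j\not\equiv t$. So both are block diagonal, with
$2\times2$ blocks on the indices $j,j+1$ for $j\equiv t$. For $t\equiv k$ put
$s(t)=|(W_t)_{k+1,k}|\le1$.

The $(k+1,k)$ entry of the identity $G_t=(Q^{(t)*}GZ^{(t+1)})\Omega_t^*$ gives
$1/\kappa\le\epsilon+\kappa|(\Omega_t)_{k+1,k}|$. Moreover
\[
(W_t)_{k+1,k}=\frac{(Y_t)_{k+1,k+1}}{(Y_{t+1})_{kk}}\,(\Omega_t)_{k+1,k},
\]
and the moduli of the diagonal entries of every $Y_t$ lie between the extreme singular
values of $V^{-1}$. Therefore
\begin{equation}\label{eq:sine}
\kappa^{-4}\le s(t)\le1\qquad(t\equiv k,\ 0\le t\le T).
\end{equation}

Now let $t\equiv k$ and $t\le T-2$. We have $X_tW_t=P_{t+2}^*\Lambda P_{t+1}=W_{t+2}X_{t+1}$.
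By (\ref{eq:xr}), the $(k+1,k)$ entry of this identity gives
$e^{\ell_{k+1}(t)}s(t)\doteq s(t+2)e^{\ell_k(t+1)}$, that is,
\[
\log s(t)-\log s(t+2)\doteq\ell_k(t+1)-\ell_{k+1}(t).
\]
By (\ref{eq:rest}), the sum $\ell_k+\ell_{k+1}=U_{k+1}-U_{k-1}$ is the same at times $t$ and
$t+1$. The right-hand side is therefore also equal to $\ell_k(t)-\ell_{k+1}(t+1)$. Adding
the two expressions, we obtain
\[
g_k(t)+g_k(t+1)\doteq2\log s(t)-2\log s(t+2).
\]

Finally, for any $t\le T$, group the terms of $x_k(t)-x_{k+1}(t)=\sum_{r<t}g_k(r)$ in pairs
$r,r+1$ with $r\equiv k$. The pairs telescope, and by (\ref{eq:sine}) they contribute at most
$8\log\kappa+1/10$ in modulus. At most two terms are left over, and each is at most
$4\log\kappa$ in modulus by (\ref{eq:weyl}).
\end{proof}

Let $J=\{a+1,\dots,a+m\}$. The third lemma says that the velocities in $J$ inherit the
spread of the $f_i$, unless momentum is being transferred.

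\begin{lemma}\label{lem:spread}
For every $t$ and every real $c$,
\[
D_m\le\tfrac12\sum_{j\in J}(\ell_j(t)-c)^2+2\sum_{k=1}^n\Delta_k(t).
\]
\end{lemma}

\begin{proof}
We omit $t$. The last row of $N$ is the last row of $R_{12}$ divided by $R_{kk}$, and
$\det(I+NN^*)\ge1+\norm{N}_F^2$. Hence $(RR^*)_{kk}\le e^{2\ell_k+2\Delta_k}$. By Hadamard's
inequality,
\[
\prod_i\frac{1+e^{2(f_i-c)}}2=\det\frac{I+e^{-2c}RR^*}2
\le\prod_ke^{2\Delta_k}\,\frac{1+e^{2(\ell_k-c)}}2 .
\]
Divide by $\prod_ie^{f_i-c}=\prod_ke^{\ell_k-c}$, and let $\phi(x)=\log\cosh(x-c)$. We get
\[
\sum_i\phi(f_i)\le\sum_k\phi(\ell_k)+2\sum_k\Delta_k .
\]
Since $\phi$ is convex and $(\ell_k)$ is a doubly stochastic image of $(f_i)$, the sum of
$\phi(\ell_k)$ over $k\notin J$ is at most the sum of the $n-m$ largest $\phi(f_i)$. Remove
these terms from the two sides. What remains on the left is at least $D_m$, and on the
right we use $\phi(x)\le(x-c)^2/2$.
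\end{proof}

\subsection*{Proof of Theorem~\ref{thm:split}}

Let $\bar x(t)$ and $\bar\ell(t)$ be the averages of $x_j(t)$ and $\ell_j(t)$ over $j\in J$. Put
$y_j=x_j-\bar x$ and $H=17\log\kappa$. By Lemma~\ref{lem:gap}, consecutive $y_j$ differ by at
most $H$, and $|y_j|\le mH$. Consider the \emph{virial}
\[
\Psi(t)=\sum_{j\in J}y_j(t)\,\ell_j(t).
\]
We have $\Psi(0)=0$, and $|\Psi(T)|\le mHS$ by (\ref{eq:weyl}). Since
$y_j(t+1)-y_j(t)=\ell_j(t)-\bar\ell(t)$ and $\ell_j(t+1)-\ell_j(t)=d_j(t)-d_{j-1}(t)$,
\begin{equation}\label{eq:virial}
\Psi(t+1)-\Psi(t)=\sum_{j\in J}\bigl(\ell_j(t)-\bar\ell(t)\bigr)^2
+\sum_{j\in J}y_j(t+1)\bigl(d_j(t)-d_{j-1}(t)\bigr).
\end{equation}
Summation by parts turns the last sum into
\[
y_{a+m}\,d_{a+m}-y_{a+1}\,d_a+\sum_{a<k<a+m}(y_k-y_{k+1})\,d_k,
\]
with $y$ taken at time $t+1$ and $d$ at time $t$. By Lemma~\ref{lem:impulse}, the total of
these expressions over $t<T$ is at most $3mHS$ in modulus. Summing (\ref{eq:virial}), we
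conclude that
\[
\sum_{t<T}\sum_{j\in J}\bigl(\ell_j(t)-\bar\ell(t)\bigr)^2\le4mHS .
\]
Now apply Lemma~\ref{lem:spread} with $c=\bar\ell(t)$, sum over $t<T$, and use
Lemma~\ref{lem:impulse} once more. Since $\log\kappa>1$, the result is
\[
T\,D_m\le2mHS+4nS\le40\,nS\log\kappa .
\]
This completes the proof. \qed

\section{Finding the two shifts}\label{sec:shifts}

We need shifts for which $S$ and $D_m$ are both of order $n$. Random antipodal points on the
Riemann sphere will do, unless the eigenvalues are concentrated near one point. We
therefore look for a M\"obius transformation that spreads the eigenvalues out.

Call a pair \emph{$K$-regular} if $\norm{A},\norm{B}\le2$ and $\norm{B^{-1}}\le K$, the
eigenvalues $\lambda_i$ of $B^{-1}A$ are at least $1/K$ apart, and its spectral projectors
have norm at most $K$. Then $|\lambda_i|\le2K$. The eigenvector matrix $V$ with unit columns
satisfies $\norm{V}\norm{V^{-1}}\le nK$, because the rows of $V^{-1}$ have the same norms as the
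projectors.

To a nonsingular $2\times2$ matrix $\Gamma$ we associate
\[
F=\Gamma_{11}A+\Gamma_{12}B,\qquad G=\Gamma_{21}A+\Gamma_{22}B,\qquad
\begin{bmatrix}\mu_i\\ \mu_i'\end{bmatrix}=\Gamma\begin{bmatrix}\lambda_i\\1\end{bmatrix}.
\]
Then $F=BV\diag(\mu_i)V^{-1}$ and $G=BV\diag(\mu_i')V^{-1}$, so $f_i=\log|\mu_i/\mu_i'|$. We do
not know the $f_i$, but their mean is
\[
\bar f=\frac1n\log\left|\frac{\det F}{\det G}\right|.
\]
Since $F$ and $G$ are Hessenberg, two QR decompositions deliver this in $O(n)$ steps and
$O(n^2)$ flops.

\subsection*{The procedure}

Let $h=10^{-3}$, $r_0=\lceil2\cdot10^6\log K\rceil$, and $\Gamma_0=I$. For
$r=0,\dots,r_0-1$, draw $\Omega$ uniformly from $SU(2)$ and compute $\bar f$ for
$\Omega\Gamma_r$. Let $y$ be the point of $[-3,3]$ nearest to the computed value, or $0$ if a
computed determinant vanishes. Set
\[
\Gamma_{r+1}=\diag\bigl(e^{-hy/2},e^{hy/2}\bigr)\,\Omega\,\Gamma_r .
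\]
Finally choose $r<r_0$ uniformly at random, draw a new $\Omega$, and let
$\Gamma=\Omega\Gamma_r$. The shifts $\rho$ and $\tau$ are the unit vectors in the directions of
$(-\Gamma_{12},\Gamma_{11})$ and $(-\Gamma_{22},\Gamma_{21})$, so that $F$ and $G$ are multiples of
$M(\rho)$ and $M(\tau)$.

Since $|y|\le3$, all of these $2\times2$ matrices have norm $K^{O(1)}$, whatever the input.
For small enough $u=K^{-O(1)}$ their determinants lie within $1/2$ of $1$.

\begin{proposition}\label{prop:shifts}
Let $(A,B)$ be a $K$-regular Hessenberg pair of order $n\ge2$, with $K\ge\max\{n,10^4\}$, and
let $m=n-2\lfloor n/40\rfloor$. Let $u$ be at most a suitable fixed negative power of $K$.
With probability at least $1/5$, the matrices $F$ and $G$ associated with the computed
$\Gamma$ satisfy
\[
S\le8n,\qquad D_m\ge n/50,\qquad\norm{F^{-1}},\ \norm{G^{-1}}\le K^{O(1)}.
\]
\end{proposition}

\begin{proof}
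Fix $\Gamma_r$, let $p_i$ be the point of the unit sphere in $\mathbb R^3$ that corresponds to
$\mu_i/\mu_i'$ under stereographic projection, and let $\bar p$ be the mean of the $p_i$. The
third coordinate of $p_i$ is $\tanh f_i$. Multiplication by $\Omega$ rotates the sphere
uniformly at random. Hence, for $\Omega\Gamma_r$, we have $\tanh f_i=p_i\cdot e$, where $e$ is a
random unit vector. Each $p_i\cdot e$ is uniform on $[-1,1]$, so
\begin{equation}\label{eq:moments}
\prob(|f_i|>x)\le2e^{-2x},\qquad\expect|f_i|=\log2,\qquad
\expect(f_i\,e)=p_i\int_0^1t\artanh t\,dt=\frac{p_i}2 .
\end{equation}

With probability at least $1-2/K$ all $|f_i|$ are at most $\log K$. On that event all
$|\mu_i|$ and $|\mu_i'|$ are at least $K^{-O(1)}$, so $\norm{F^{-1}},\norm{G^{-1}}\le K^{O(1)}$.
Rounding errors in $\Gamma$ then change each $f_i$ by at most $K^{O(1)}u$, and the backward
stability of the QR decomposition gives $\bar f$ to the same accuracy. By convexity and
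(\ref{eq:moments}), the truncation of $\bar f$ to $[-3,3]$ changes it by at most $e^{-6}$ in
expectation. Altogether
\[
\expect|y-\bar f|\le e^{-6}+12/K+K^{O(1)}u\le0.005 .
\]

Consider $\Phi(\Gamma)=\frac1n\sum_i\log(|\mu_i|^2+|\mu_i'|^2)$. It is not changed by $\Omega$.
Since the second derivative of $\log\cosh$ is at most $1$, the diagonal factor changes it by
\[
\frac1n\sum_i\bigl(\log\cosh(f_i-hy)-\log\cosh f_i\bigr)\le-hy\,(\bar p\cdot e)+\tfrac92h^2 .
\]
Rounding errors in the update change it by at most $K^{O(1)}u\le0.0005h$. Using
(\ref{eq:moments}), we obtain
\[
\expect\bigl(\Phi(\Gamma_{r+1})\mid\Gamma_r\bigr)\le
\Phi(\Gamma_r)-h\bigl(\tfrac12\norm{\bar p}^2-0.01\bigr).
\]
We have $\Phi(\Gamma_0)\le3\log K$. For $i\ne j$ the product of the lengths of $(\mu_i,\mu_i')$
and $(\mu_j,\mu_j')$ is at least $|\det\Gamma|\,|\lambda_i-\lambda_j|\ge1/(2K)$. Averaging the
logarithm over all pairs shows that $\Phi\ge-2\log K$ throughout. For the randomly chosen
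$r$ it follows that
\[
\expect\norm{\bar p}^2\le0.02+\frac{10\log K}{hr_0}\le\frac1{40}.
\]
Thus $\norm{\bar p}\le1/2$ with probability at least $9/10$.

Suppose this is the case, and apply the last rotation. The variances, taken over $i$, of the
three coordinates of the rotated points add up to $1-\norm{\bar p}^2\ge3/4$. By symmetry, the
numbers $\tanh f_i$ have variance at least $1/4$ with probability at least $1/3$. By
Markov's inequality $\sum_i|f_i|\le7n$ with probability at least $9/10$. Both events occur,
together with $\max_i|f_i|\le\log K$, with overall probability at least
$0.9\,(1/3-0.1-2/K)>1/5$.

In that case let $c$ be real and $|I|=m$. At most $n/20$ indices are missing from $I$, so
\[
\sum_{i\in I}(\tanh f_i-\tanh c)^2\ge\frac n4-4\cdot\frac n{20}=\frac n{20}.
\]
If $w=\tanh((f-c)/2)$, then
\[
|\tanh f-\tanh c|=\frac{2|\sinh(f-c)|}{\cosh(f+c)+\cosh(f-c)}\le2|w|,\qquad
\log\cosh(f-c)=\log\frac{1+w^2}{1-w^2}\ge2w^2 .
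\]
Hence $D_m\ge n/40$ and $S\le7n+1$. The stated bounds leave room for the rounding error in
the final $\Gamma$.
\end{proof}

\section{Using Theorem~\ref{thm:split}}\label{sec:use}

It remains to show that the blocks we meet are $K$-regular. The following lemma is a form
of pseudospectral shattering. The argument is that of \cite{BKMS21,BGKS23}, which was
extended to pencils in \cite{DDS23}. We include it for completeness.

\begin{lemma}\label{lem:reg}
There is a $K=(n/\delta)^{O(1)}$, depending only on $n$ and $\delta$, with the following
property. If $\norm{A},\norm{B}\le1$, then with probability at least $0.95$ both
$\norm{\gamma N_i}_F$ are at most $\delta/10$ and every pair within $1/K$ of
$(\tilde A,\tilde B)$ is $K$-regular.
\end{lemma}

\begin{proof}
Let $X$ be a fixed matrix plus $\gamma N_i$, with singular values $s_1\ge\dots\ge s_n$. We claim
that
\begin{equation}\label{eq:small}
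\prob(s_n\le x)\le(nx/\gamma)^2,\qquad\prob(s_{n-1}\le x)\le n^2(nx/\gamma)^8 .
\end{equation}
If $s_n\le x$, some column is within $\sqrt n\,x$ of the span of the others. If
$s_{n-1}\le x$, then $\norm{XY}\le x$ for some $n\times2$ matrix $Y$ with orthonormal columns. By
the Cauchy--Binet formula, $Y$ has a $2\times2$ submatrix whose inverse has norm at most $n$.
So some two columns of $X$ are each within $nx$ of the span of the other $n-2$. Now
condition on the other columns, and use the fact that a complex Gaussian of variance
$\gamma^2$ lies in a given disk of radius $r$ with probability at most $r^2/\gamma^2$. There is one
such Gaussian in the first case and there are four independent ones in the second. This
proves (\ref{eq:small}).

With probability at least $0.97$ both $\norm{N_i}_F\le10n$ and $\norm{\tilde B^{-1}}\le10n/\gamma$.
The eigenvalues of $C=\tilde B^{-1}\tilde A$ then have modulus at most $R=20n/\gamma$. Condition
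on a $\tilde B$ that satisfies these bounds. We have $s_j(z\tilde B-\tilde A)\le2s_j(zI-C)$, so
(\ref{eq:small}) holds for $zI-C$ with $2x$ in place of $x$ on the right-hand sides.

The eigenvalues are almost surely simple. If the projector belonging to $\lambda_i$ has norm
$\pi_i$, then the part of $\{z:s_n(zI-C)\le x\}$ near $\lambda_i$ has area asymptotic to
$\pi(\pi_ix)^2$ as $x\to0$. Integrating (\ref{eq:small}) over $|z|\le2R$ and using Fatou's
lemma, we get $\expect\sum_{|\lambda_i|\le R}\pi_i^2\le(4Rn/\gamma)^2$. After excluding a further
probability $0.01$, all $\pi_i$ are at most $K_1=40Rn/\gamma$.

Suppose that two eigenvalues are within $r\le1$ of each other. Then
$s_{n-1}(zI-C)\le2rnK_1$ throughout a disk of radius $r$. By (\ref{eq:small}) and Markov's
inequality for the area, this has probability at most $4R^2n^2(4n^2K_1r/\gamma)^8/r^2$. Choose
$r=(\delta/n)^{O(1)}$ to make this at most $0.01$.

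On the circles of radius $r/3$ about the eigenvalues, the resolvent of $C$ now has norm at
most $3nK_1/r$. A perturbation of $C$ of norm at most $r/(6nK_1)$ at most doubles this bound.
It therefore leaves exactly one eigenvalue inside each circle, with a projector of norm at
most $2nK_1$. A perturbation of the pair by a small $\zeta$ changes $C$ by at most
$(n/\delta)^{O(1)}\zeta$, and the lemma follows.
\end{proof}

The lemma remains true if $K$ is increased, and we take $K\ge\max\{10^4,2n/\delta\}$.

Notice that $K$-regularity is invariant under unitary equivalence. It also passes from a
block triangular pair to its diagonal blocks, because the spectral projectors of a diagonal
block of $B^{-1}A$ are diagonal blocks of the projectors of $B^{-1}A$. The same observation is
used in \cite{Col26}.

\subsection*{Proof of Theorem~\ref{thm:main}}

By a \emph{run} we mean the computation from (\ref{eq:pert}) until it either finishes or
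starts over. Let $\theta=39/40$. There are at most $2^d$ blocks at depth $d$. Each has order at
most $\theta^dn$, and their orders add up to at most $n$. An attempt on a block of order $\nu$
takes $O(\nu L)$ steps and $O(\nu^2L)$ moves. The reduction takes $O(n\log n)$ steps. Since
$\sum_d(d+1)\theta^d$ converges, every run takes $O(nL)$ steps and $O(n^2L)$ moves.

Next we bound the backward error. Zero subdiagonal pairs remain zero, so at most $n-1$
deflations change the pair. Together they change it by at most $2n\eta=1/(4K)$. By
Lemma~\ref{lem:move} and Proposition~\ref{prop:reduce}, all other errors add up to at most
$n^{O(1)}L\sqrt u$, as do the errors in the accumulated transformations. For small enough
$u$ the stored pair therefore stays within $1/K$ of a pair that is unitarily equivalent to
$(\tilde A,\tilde B)$. Any run that finishes has a backward error of at most
$\delta/4+1/K\le\delta$.

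Finally we show that a run is likely to finish. Assume the event of Lemma~\ref{lem:reg}.
Then every block is $K$-regular at the start of every attempt. Consider an attempt on a block
of order $\nu$, and condition on everything that precedes it. With probability at least
$1/5$ the conclusion of Proposition~\ref{prop:shifts} holds. We claim that the attempt then
succeeds.

Suppose that it fails. Then no deflation took place, so after every step each middle
subdiagonal pair had norm at least $\eta/2$. By Lemma~\ref{lem:move}, the last $T+1$ steps
form an $\epsilon$-stream for $(F,G)$ with $\epsilon=O(\norm{\Gamma}\nu T\sqrt u)$. If a subdiagonal
pair equals $\xi\rho$, the corresponding entry of $G$ has modulus at least
$|\xi|\,|\det\Gamma|/\norm{\Gamma}$. So for small enough $u$,
\[
|(G_t)_{k+1,k}|\ge\frac{\eta}{8\norm{\Gamma}}\qquad\mbox{at all middle positions }k\equiv t .
\]
We fix $\kappa=K^{O(1)}$ so that it exceeds $n+1$, $nK$, and our bounds for $8\norm{\Gamma}/\eta$,
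$\norm{F^{\pm1}}$, and $\norm{G^{\pm1}}$. This choice does not depend on $T$ or $u$. It determines
$T$, and after that we choose the exponent $c$ so that $\epsilon\le\kappa^{-c_0}/T$ and all
earlier requirements on $u$ are met. Theorem~\ref{thm:split}, with
$a=\lfloor\nu/40\rfloor$ and $m=\nu-2a$, gives
\[
T\cdot\frac{\nu}{50}\le40\,\nu\cdot8\nu\log\kappa,\qquad\mbox{that is,}\qquad
T\le16000\,\nu\log\kappa .
\]
This contradicts the choice of $T$ and proves the claim.

The probability that some block uses up all of its attempts is thus at most
$\sum_d2^d(4/5)^{20(d+1)}<0.02$. Each run finishes with probability greater than $0.9$, so the
expected number of runs is less than $2$. \qed

\section{Variations and limits}\label{sec:var}

\subsection*{Blocking the streams}

Let $\omega$ be larger than the exponent of matrix multiplication, so that $\omega>2$. Products
and QR decompositions of $n\times n$ matrices can be computed in $O(n^\omega)$ flops, with
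normwise relative error (backward error in the case of QR) at most $n^{O(1)}u$
\cite{DDHK07,DDH07}.

We describe the blocking in a form that also covers the reduction. Divide the indices into
$N$ consecutive groups of size at most $b$. A \emph{task} at position $i\le N+1$ has a
\emph{window}, which is an interval of indices lying in groups $i-4,\dots,i$. From the
principal subpair $X$ on its window it computes, in $O(b^\omega)$ flops, approximations to
unitary matrices $Q$ and $Z$ that act within the window. These are to be applied to the whole
pair, and their errors are at most $O(b^{O(1)}u)$. The task replaces $X$ itself by $Q^*XZ+E$,
where $E$ accounts for rounding and for any entries that are set to zero or projected. A
\emph{sweep} is a sequence of tasks at strictly increasing positions.

Given the matrices $Q$, $Z$, and $E$ that the tasks produce in some execution, the
\emph{reference computation} applies them in exact arithmetic in the original order.

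\begin{lemma}\label{lem:block}
Consider $w$ consecutive sweeps on a pair whose norm remains $O(1)$.
\begin{enumerate}
\item[(a)] The tasks can be arranged in $O(w+N)$ rounds, with disjoint windows in each round.
\item[(b)] They can also be executed, and their transformations accumulated, in
$O((1+w/N)(Nb)^\omega)$ flops. The input and output of every task, and the final results, are
then within $w(Nb)^{O(1)}u$ of those of the reference computation.
\end{enumerate}
\end{lemma}

\begin{proof}
Tasks with disjoint windows commute and do not affect each other's data. Give the task at
position $i$ of sweep $p$ the coordinates $(p,q)$, where $q=i+4p$. Overlapping windows belong
to positions that differ by at most $4$. Hence, of two overlapping tasks, the later has both
coordinates at least as large as the earlier. Grouping the tasks by the value of $p+q$ proves
(a).

For (b), consider the tasks in a square of side $s$ in the $(p,q)$ plane, where $s$ is a
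power of two. The smallest interval that contains their windows has length $O(sb)$. We
process the square on the principal subpair of that interval by treating its four quarters
recursively, in lexicographic order. After each quarter we apply its accumulated
transformations to the rest of the subpair and multiply them into the transformations of
the square. The cost satisfies $C(s)\le4C(s/2)+O((sb)^\omega)$, so $C(s)=O((sb)^\omega)$. All tasks
are covered by $O(1+w/N)$ squares of side between $N$ and $2N$, which we process in the same
way.

The reference computation is an affine map whose linear part is an isometry, so it does not
amplify errors in its input. The largest discrepancy $e(s)$ created in a square therefore
satisfies $e(s)\le O(1)\,e(s/2)+(sb)^{O(1)}u$. This gives $e(s)\le(Nb)^{O(1)}u$, and the
contributions of the top-level squares add.
\end{proof}

We use one more observation. In both of our applications, an entry that ought to be zero
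after a task either is set to zero by that task or is obtained by unitary mixing of entries
that ought to have been zero before. In the reference computation, therefore, a task
increases the Frobenius norm of all such entries by no more than the Frobenius norms of its
$E$ and of the discrepancy in (b).

\subsection*{Reduction to a Hessenberg pair}

We use the familiar device of repeatedly halving the bandwidth; compare
\cite{Sch73,Sch88,DacKag99}.

\begin{proposition}\label{prop:reduce}
A pair of norm $O(1)$ can be reduced to Hessenberg-triangular form, with backward error
$n^{O(1)}u$, in $O(n\log n)$ steps or in $O(n^\omega\log n)$ flops.
\end{proposition}

\begin{proof}
A QR or RQ decomposition of order $b$ takes $O(b)$ steps \cite{SamKuc78}. First make $B$
triangular. Suppose that $A$ is block Hessenberg for groups of size $2b$, the last group
being possibly smaller. This is trivially so if $2b\ge n$. For groups of size $b$, the matrix
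$A$ then has $v=3$ block subdiagonals. We remove the outermost one for $v=3$ and then for
$v=2$.

Sweep $j$ starts with $(i,l)=(j+v,j)$ and continues while $i\le N$. Its task at position $i$
annihilates the block $A_{il}$ by a transformation of block rows $i-1$ and $i$. It then
restores the triangular form of $B$ by a transformation of block columns $i-1$ and $i$. This
fills in only the block $A_{i+v,i-1}$, and the sweep goes on with $(i+v,i-1)$ in place of
$(i,l)$. Each window lies in groups $i-4,\dots,i$, and there are fewer than $N$ sweeps.

By Lemma~\ref{lem:block}, passing from $2b$ to $b$ takes $O(Nb)=O(n)$ steps or $O(n^\omega)$
flops. Each task is backward stable. By the observation above, the entries that we discard
at the end have size $n^{O(1)}u$. After $\lceil\log_2n\rceil$ halvings we reach $b=1$.
\end{proof}

\begin{theorem}\label{thm:fast}
For every $\omega$ larger than the exponent of matrix multiplication, the blocked algorithm
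delivers the output of Theorem~\ref{thm:main}, with $O(\log(n/\delta))$ bits of precision, in
an expected $O(n^\omega\log(n/\delta))$ flops.
\end{theorem}

\begin{proof}
Take $b=1$, and regard move $j$ as a task at position $j+1$ with window $\{j-1,j,j+1\}$,
truncated at the ends of the block. Each step of the streams is then a sweep. Except at the
ends, the moves of a square touch neither the first row nor the last column of its interval.
So only the strips above and to the right of the interval have to be updated by matrix
multiplication. The subdiagonal pairs are changed only by the moves themselves, the zeros
below them remain exact, and Lemma~\ref{lem:move} applies to each move as before.

The reference computation differs from an exact unitary equivalence by at most the sum of
the norms of the matrices $E$. By Lemma~\ref{lem:block}(b), its subdiagonal pairs are within
$n^{O(1)}Lu$ of the computed ones at all times. In an attempt without deflations, its entries
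below the subdiagonal are at most $n^{O(1)}L^2\sqrt u$, by the observation above. Such an
attempt therefore still yields an $\epsilon$-stream with $\epsilon\le(n/\delta)^{O(1)}\sqrt u$.
The proof of Theorem~\ref{thm:main} applies, with a larger exponent $c$.

An attempt on a block of order $\nu$ costs $O(\nu^\omega L)$ flops, and applying its
transformations outside the block costs $O(n\nu^{\omega-1})$. The blocks at depth $d$ together
cost $O((d+1)\theta^{d(\omega-2)}n^\omega L)$. These costs are summable, and
Proposition~\ref{prop:reduce} takes care of the reduction.
\end{proof}

\subsection*{How many moves are needed?}

Even a perfect knowledge of the eigenvalues cannot save more than the logarithm in
Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:lower}
Let $A$ be the cyclic downshift matrix, let $B=I$, and let $\delta$ be a sufficiently small
multiple of $n^{-3}$. Any sequence of moves, with any shifts, that brings $(A,B)$ within
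$\delta$ of a triangular pair has at least $n^2/6-n$ moves. If it is arranged in steps of
disjoint cores, there are at least $n/4-2$ steps.
\end{proposition}

\begin{proof}
Let $Q$ and $Z$ be the accumulated transformations, let $m_k$ be the number of cores of the
form $Z_k$, and let $\Pi$ be the orthogonal projector onto $Z\eee_k$. Only those $m_k$ cores
change this space, and each preserves a subspace of codimension one. Hence
\[
k-m_k\le\dim(Z\eee_k\cap\eee_k)\le\Pi_{11}+\dots+\Pi_{kk}.
\]
The matrix $Z^*AZ=(Q^*Z)^{-1}Q^*AZ$ is within $O(\delta)$ of a triangular matrix. It is unitary,
so its two off-diagonal blocks have the same Frobenius norm. Therefore
$\norm{A^*\Pi A-\Pi}=O(\sqrt n\,\delta)$. This means that consecutive diagonal entries of $\Pi$
differ by $O(\sqrt n\,\delta)$, so each equals $k/n+O(n^{3/2}\delta)$. We conclude that
$m_k\ge k(n-k)/n-1$. Now sum over $k$, or take $k=\lfloor n/2\rfloor$.
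\end{proof}

\section{Connections to earlier work}

\subsection*{Global convergence and complexity}

Banks, Garza-Vargas, and Srivastava \cite{BGS1,BGS2} proved rapid global convergence of a
shifted QR algorithm for randomly perturbed nonsymmetric matrices. Their shifts are built
from Ritz values and are recomputed on every iteration. Up to doubly logarithmic factors,
the iteration needs $O(n^3L^2)$ flops and $O(L^2)$ bits, and the Ritz values require higher
precision. They ask whether $O(L)$ bits suffice, and they identify the need for forward
stability of a long sequence of QR steps as the obstacle. Theorem~\ref{thm:split} does not
need forward stability.

The other known approach is spectral divide and conquer. It diagonalizes a matrix in
$O(n^\omega L^2)$ flops with $O(L^4\log n)$ bits \cite{BGKS23}, and a pencil in $O(n^\omega L^2)$
flops in exact arithmetic \cite{DDS23}. Colbrook \cite{Col26} recently computed the Schur
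form of a matrix in $O(n^3L^2)$ flops with $O(L)$ bits, which settled Problem~3.3 of
\cite{Ams26}. Theorem~\ref{thm:fast} has a smaller flop count than each of these, uses $O(L)$
bits, and covers pencils. The random perturbation is borrowed from this line of work.

\subsection*{Pipelined and blocked iterations}

The effect of out-of-date shifts on pipelined QR iterations was studied by van de Geijn
\cite{Gei93} and Watkins \cite{Wat94}. Stewart \cite{Ste85} and Charlier and Van Dooren
\cite{ChaVan89} proposed Jacobi-like methods for the Schur form that work with layers of
adjacent cores, as ours does, but without a general convergence guarantee. Accumulating
local transformations for matrix multiplication is standard practice \cite{BrByMa02}. The
recursion in Lemma~\ref{lem:block} is the space-time subdivision used for stencil
computations \cite{FriStr05}. It pays off here because $\Omega(n)$ useful shifts are available
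at once.

\subsection*{Particles and barycenters}

The relationship between the QR algorithm and the Toda lattice is classical
\cite{Sym82,DeNaTo83}, as is Moser's result \cite{Mos75} that the particles eventually fly
apart. So is the monotonicity of leading minors that underlies Lemma~\ref{lem:impulse}. The
virial goes back to Clausius. We have not seen it used to bound a deflation time. The
function $\Phi$ of Section~\ref{sec:shifts} is minimized at the conformal barycenter of Douady
and Earle \cite{DouEar86}, and our procedure is a stochastic gradient method for it.

\section{Conclusions}

We have shown that the two proposals of \cite{CaMaVaWa20}, steady streams and splitting in
the middle, can both be realized with a single pair of constant shifts per split. There are
two main consequences. 1)~Pole swapping converges globally, in floating-point arithmetic,
in a number of parallel steps that is within a logarithmic factor of the best possible for
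such algorithms. 2)~An iteration of QZ type computes the generalized Schur form in nearly
matrix multiplication time with logarithmic precision. We do not know whether the
logarithmic factor or the random perturbation can be removed.

\end{document}
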